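\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[left=3cm,right=3cm]{geometry}
\usepackage{parskip}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{prop}{Proposition}[subsection]
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[prop]{Definition}
\newtheorem{rem}[prop]{Remark}
\newtheorem*{ex}{Example}

\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SWF}{\mathrm{SWF}}
\newcommand{\sw}{\mathrm{sw}}
\newcommand{\Pin}{\mathrm{Pin}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
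\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\pair}[2]{\langle #1\,|\,#2\rangle}

\title{Seiberg--Witten Floer Homotopy Types and Twisted Spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Dirac operators of a closed spin$^c$ three-manifold $Y$ determine a twist of equivariant stable homotopy theory over the Picard torus of $Y$. For every $Y$ and every spin$^c$ structure, we construct a Seiberg--Witten Floer homotopy type as a compact twisted spectrum, as Furuta and Douglas predicted. We also construct relative Bauer--Furuta invariants of all compact spin$^c$ four-manifolds, and prove a gluing law along an arbitrary three-manifold. The Floer spectrum is split off from a finite colimit of semi-infinite Thom spectra by the idempotent of a long cylinder. For rational homology spheres it is Manolescu's spectrum.
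\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section*{Introduction}

\subsection*{Background and Aim}
This paper constructs a Seiberg--Witten Floer homotopy type for an arbitrary closed three-manifold, and proves the gluing law for Bauer--Furuta invariants along it. We begin with the reason why such a homotopy type has to be twisted.

When Cohen, Jones and Segal \cite{CJS} asked for stable homotopy types behind Floer homology, they also found an obstruction. The Hessians of a Floer functional form a family of self-adjoint Fredholm operators, the \emph{polarization}, classified by a map to $U/O$. If this map is essential, the negative eigenspaces cannot be compared with a fixed one. With Seiberg--Witten theory in mind, Furuta \cite{Fur} proposed to let the polarization twist the category of spectra. The resulting \emph{twisted spectra} were developed by Douglas \cite{Dou} and by Hedenlund and Moulinos \cite{HM}. Hedenlund and Oldervoll \cite{HO} have now shown that flow categories structured by a map $\mu$ to $U/O$ form the $\infty$-category of $\mu$-twisted presheaves. A Floer theory which supplies such a flow category therefore has a twisted homotopy type.

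That theorem does not reach Furuta's own example. Seiberg--Witten homotopy types owe their strength to a symmetry group, and equivariant transversality fails at the reducible solutions. They have instead been built by finite-dimensional approximation. The polarization is the family of Dirac operators over the Picard torus
\[
P(Y)=H^1(Y;\bR)/H^1(Y;\bZ).
\]
It can be trivial only if $c_1$ is torsion and the triple cup product on $H^1(Y)$ vanishes \cite{KMan}. The known constructions are as follows.
\begin{enumerate}
\item For $b_1(Y)=0$, Manolescu constructed the Floer spectrum \cite{Man03,Man16} and proved the gluing law \cite{Man07} for the invariants of Bauer and Furuta \cite{BF}.
\item For $b_1(Y)=1$ and non-torsion $c_1$, Kronheimer and Manolescu \cite{KMan} obtained periodic pro-spectra.
\item For general $Y$, Khandhawit, Lin and Sasahira \cite{KLS1} pass to the universal cover of $P(Y)$ and obtain ind- and pro-spectra. Their gluing theorem \cite{KLS2} has homological hypotheses, and recovers the Bauer--Furuta invariant only over a subtorus of the Picard torus of the four-manifold.
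\item For trivial polarization, Sasahira and Stoffregen \cite{SS} construct a spectrum parametrized by $P(Y)$. They leave gluing open.
\end{enumerate}
A twisted construction has also been announced by Behrens, Hedenlund and Kragh; we have not seen its details. Our aim is to give the construction and the gluing law with no hypothesis on the manifolds.

\subsection*{Main Results}
Let $G$ be the circle $\bT$ if the manifolds are spin$^c$, or $\Pin(2)$ if they are spin. The polarization of $Y$ defines a twist $\tau$ on $P=P(Y)$, and so an $\infty$-category $\Sp^G(P;\tau)$ of twisted genuine $G$-spectra. Write $\Delta$ for the diagonal of $P$, and $p$ for any map to a point.

\begin{main}\label{thm:A}
Every closed connected spin$^c$ three-manifold $Y$ has an invariant $\SWF(Y)\in\Sp^G(P;\tau)$ with the following properties.
\begin{enumerate}
\item It is a compact object, and $\SWF(-Y)$ is its dual. That is, there are an invertible twisted spectrum $\Theta$ on $P$ and a pairing $\varepsilon\colon\SWF(Y)\boxtimes\SWF(-Y)\to\Delta_!\Theta$ which induces, for all $E$, an equivalence
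\[
p_!\bigl(\Theta^{-1}\otimes\SWF(-Y)\otimes E\bigr)\simeq\map(\SWF(Y),E).
\]
\item Its geometric $\bT$-fixed points are the constant sphere spectrum over $P$.
\item If $b_1(Y)=0$, it is Manolescu's spectrum, up to the grading shift which depends on the metric.
\item There is an equivalence $\SWF(Y_1\#Y_2)\simeq\SWF(Y_1)\boxtimes\SWF(Y_2)$ covering an equivalence of twists.
\end{enumerate}
\end{main}

For disconnected $Y$ we take external products. A compact four-manifold $X$ will be \emph{marked} by a graph, which plays the role of a base point. Its configuration space $\cB(X)$ is homotopy equivalent to a union of tori, and restriction gives a map $r\colon\cB(X)\to P(\partial X)$. The linearized equations define an invertible twisted spectrum $\xi_X$ on $\cB(X)$, whose twist is opposite to $r^*\tau$.

\begin{main}\label{thm:B}
Every marked spin$^c$ four-manifold $X$ has an invariant
\[
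\psi_X\in\pi_0^G\,p_!\bigl(\xi_X\otimes r^*\SWF(\partial X)\bigr)
\]
with the following properties.
\begin{enumerate}
\item It is multiplicative under disjoint union, and the cylinder on $Y$ induces the identity of $\SWF(Y)$.
\item Suppose that $X'$ is obtained from $X$ by identifying two boundary components $Y$ and $-Y$. Then
\[
\varepsilon_*(\psi_X)=\sum\psi_{X'},
\]
where the sum is over the ways of gluing the spin$^c$ structure, taken up to conjugation when $G=\Pin(2)$. The terms lie in distinct direct summands, and only finitely many are non-zero.
\item If $X$ is closed, connected and marked by a point, then $\psi_X$ is the Bauer--Furuta invariant.
\end{enumerate}
\end{main}

The hypersurface $Y$ need not separate $X'$. The precise form of (2) is Theorem~\ref{thm:gluing}.

We now describe the method. A finite-dimensional approximation of the flow needs a spectral cutoff over all of $P$, and the polarization is the obstruction to having one. Local cutoffs do not help directly, since trajectories travel around $P$. We therefore do not approximate the flow. The construction has three steps.

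First, we take a neighbourhood $O$ of the set of endpoints of bounded half-trajectories. It is an open set in a Hilbert bundle over $P$, so it can be cut up over $P$. Local cutoffs give Thom spectra of pairs, and a finite colimit assembles them to a twisted spectrum $F(Y)$. This object is not an invariant.

Second, the polarization is trivial over the configuration space of any four-manifold. After attaching a long neck to $X$, an Atiyah--Patodi--Singer boundary problem therefore gives a class with coefficients in $F(\partial X)$. The polarization of $Y\sqcup-Y$ is also trivial near the diagonal, and one particular boundary condition there gives the pairing $\varepsilon$. Rotating this condition into the condition that the two boundary values agree proves the gluing law.

Third, the gluing law makes the class of the cylinder an idempotent of $F(Y)$. We define $\SWF(Y)$ to be its image. Invariance, duality and compactness then follow formally.

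Several ingredients come from elsewhere. The view of relative invariants as semi-infinite cycles is Atiyah's \cite{Ati}, and Lipyanskiy \cite{Lip} developed it for homology and bordism groups. Spectral sections are due to Melrose and Piazza \cite{MP}. A deformation of boundary conditions is also at the heart of \cite{Man07}. Splitting the idempotent of a cylinder is a standard device in topological field theory, and markings by graphs appear in Zemke's work \cite{Zem}. The surgery argument for connected sums is the one which Dai, Sasahira and Stoffregen \cite{DSS} use for rational homology spheres.

Two comparisons are not made here. For $b_1(Y)>0$ we do not identify the homology of $\SWF(Y)$ with monopole Floer homology; for $b_1(Y)=0$ this follows from Theorem~\ref{thm:A}(3) and \cite{LM}. We also do not compare $\SWF(Y)$ with the spectra of \cite{KMan,KLS1,SS} when $b_1(Y)>0$.

\subsection*{Examples}
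\begin{ex}
The torus $T^3$, and more generally $S^1\times\Sigma_g$ for $g\ge1$, has non-zero triple cup product. Theorem~\ref{thm:B} expresses the full Bauer--Furuta invariant of a fibre sum, a knot surgery or a logarithmic transform, in each spin$^c$ structure separately, through the invariants of the pieces.
\end{ex}

\begin{ex}
Suppose that $c_1$ is not torsion, and let $E$ be a fibre of $\SWF(Y)$. Transport around a loop with spectral flow $d\ne0$ gives $E\simeq\Sigma^{d\mathbb{C}}E$. If $E$ were a compact $\bT$-spectrum, its underlying homology would vanish. The localization theorem would then contradict Theorem~\ref{thm:A}(2). So the finiteness of $\SWF(Y)$ is a property of the twisted spectrum which none of its fibres has.
\end{ex}

\begin{ex}
After forgetting the group, $\tau$ is obtained by the $J$-homomorphism from a map $\mu\colon P\to B(\bZ\times BO)\simeq U/O$. By \cite{HO} and Theorem~\ref{thm:A}(1), every $Y$ therefore determines a $\mu$-structured flow category, which is a retract of a finite one.
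\end{ex}

\subsection*{Terminology and Notation}
\begin{itemize}
\item Three- and four-manifolds are smooth and oriented. We write $\Pin(2)=\bT\cup j\bT$.
\item All maps, subsets, bundles and sections are $G$-equivariant or $G$-invariant.
\item We often omit pullbacks of bundles and twists from the notation.
\item For an untwisted parametrized spectrum $E$ on $B$, we put $h(B;E)=\pi_0^G(p_!E)$.
\end{itemize}

\section{Twisted Spectra and Virtual Classes}

This section contains the homotopy theory. We first define the twist in which semi-infinite bundles have Thom objects. We then introduce Thom spectra of pairs, and recall the virtual class of a Fredholm section.

\subsection{Polarized bundles}
For a $G$-space $B$, let $\Sp^G(B)$ be the stable presentably symmetric monoidal $\infty$-category of genuine $G$-spectra parametrized by $B$ \cite{MS,Cno}. We use the following properties. It depends only on the weak $G$-homotopy type of $B$, and takes homotopy colimits to limits. Pullback $f^*$ has a left adjoint $f_!$, which satisfies the projection formula and base change for homotopy pullbacks. Vector bundles $V$ have invertible Thom objects $S^V$, symmetric monoidally in $V$. The geometric fixed point functor $\Phi^{\bT}$ commutes with these operations and with colimits.

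A \emph{twist} $\tau$ on $B$ is a bundle of $\infty$-categories glued from the $\Sp^G(U)$, for $U\subset B$ open, by tensoring with invertible objects. Its sections form $\Sp^G(B;\tau)$. Twists can be pulled back and added, and the tensor product adds twists. The properties above are local on the target of $f$, so they hold for twisted spectra. For the trivial group this is the theory of \cite{Dou,HM}.

\begin{definition}
Let $P$ be a closed $G$-manifold with trivial $\bT$-action. A \emph{polarized bundle} is a smooth Hilbert bundle $H\to P$ with a family $D$ of self-adjoint operators with compact resolvent, subject to two conditions.
\begin{enumerate}
\item The family $f(D)$ is smooth for every smooth function $f$ which is constant near $+\infty$ and near $-\infty$.
\item $H$ is the sum of a real bundle $H^{\bT}$ with trivial $\bT$-action and a complex bundle on which $\bT$ acts by scalars. On each summand $D$ is unbounded in both directions. If $G=\Pin(2)$, then $j$ acts by $-1$ on $H^{\bT}$ over $P^G$.
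\end{enumerate}
\end{definition}

We write $H_{<\lambda}$, $H_{[\lambda,\mu]}$ and so on for spectral subspaces, and $\Pi_{<\lambda}$, $\Pi_{[\lambda,\mu]}$ for the projections onto them. The orthogonal projection onto a subspace $Q$ is $\Pi_Q$, and quotients are identified with orthogonal complements. Let $g\colon\bR\to[0,1]$ be a smooth function equal to $1$ near $-\infty$ and to $0$ near $+\infty$.

\begin{definition}
A \emph{spectral section} over $B\to P$ is a subbundle $Q$ of the pullback of $H$ such that, locally on $B$, we have $H_{<-\mu}\subset Q\subset H_{<\mu}$ for some $\mu$. We take it to be smooth when $B$ is a manifold.
\end{definition}

If $Q'\subset Q$ are spectral sections, then $Q/Q'$ has finite rank.

\begin{lem}\label{lem:twist}
There is a twist $\tau$ on $P$ such that each spectral section $Q$ over $B\to P$ has an invertible Thom object $S^Q\in\Sp^G(B;\tau)$. These objects are natural in $B$, and come with coherent equivalences
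\[
S^Q\simeq S^{Q/Q'}\otimes S^{Q'}\qquad\text{for }Q'\subset Q.
\]
\end{lem}
\begin{proof}
Consider the pairs $(U,Q)$ with $U\subset P$ open and $Q$ a spectral section over $U$, ordered by inclusion in both entries. Send $(U,Q)$ to $\Sp^G(U)$, and send an inclusion to $E\mapsto S^{Q/Q'}\otimes E|_{U'}$. This is a functor, since $Q/Q''=Q/Q'\oplus Q'/Q''$.

The space $H_{<-\mu}$ is a spectral section wherever $-\mu$ is not an eigenvalue. So spectral sections exist locally, and any two locally contain a third. The pairs for which $U$ contains a given point thus form a cofiltered poset. By the Seifert--van Kampen theorem \cite[Theorem A.3.1]{HA}, applied to each fixed set, $P$ is the homotopy colimit of the $U$. The diagram therefore descends to a twist, with a trivialization for each $(U,Q)$. Let $S^Q$ correspond to the unit under this trivialization. The same recipe over $B$ gives the pullback twist, because the pairs pulled back from $P$ already have homotopy colimit $B$.
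\end{proof}

We call a manifold $B\to P$ with trivial $\bT$-action \emph{unobstructed} if $H$ has over $B$ a continuous family of orthogonal projections $\Pi$ with $\Pi-g(D)$ compact. The next lemma is an equivariant form of results in \cite{MP}.

\begin{lem}\label{lem:high}
\begin{enumerate}
\item Being unobstructed depends only on the homotopy class of $B\to P$.
\item Let $B$ be unobstructed and finite-dimensional. For every $\lambda$, every compact subset of $B$ has a neighbourhood with a spectral section contained in $H_{<-\lambda}$.
\item A spectral section over a closed submanifold of $P$ extends to a neighbourhood.
\end{enumerate}
\end{lem}
\begin{proof}
The projections in question form a locally trivial $G$-fibre bundle over $P$, which gives (1).

For (2), we may assume that $B$ is a compact manifold with boundary and that $g$ is supported in $(-\infty,-\lambda)$. The unitary groups of infinite-dimensional real, complex and quaternionic Hilbert space are contractible \cite{Kui}. By induction over cells, the range of $\Pi$ is therefore equivariantly a product bundle. So there are finite rank subprojections $p_n$ converging strongly to $\Pi$. The family $(1-g(D))\Pi$ is compact, so $(1-g(D))(\Pi-p_n)\to0$ uniformly. Put $\Pi'=\Pi-p_n$ for large $n$, and abbreviate $g(D)$ to $g$. Then $g\Pi'g$ is close to $\Pi'$ and differs from $g^2$ by a compact family. Let $\chi$ be a compactly supported function of $D$ which equals $1$ on a long interval. Then
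\[
g^2+\chi\,(g\Pi'g-g^2)\,\chi
\]
is still close to $\Pi'$, and remains so if $\Pi'$ is smoothed. It vanishes on $H_{\ge-\lambda}$ and is the identity on $H_{<-\mu}$ for large $\mu$. Its spectral subspace for $(\frac12,\infty)$ is the required section.

For (3), extend the projection $\Pi$ to a tubular neighbourhood by (1). If $\chi$ is wide enough, then $g+\chi(\Pi-g)\chi$ equals $\Pi$ on the submanifold. Take its spectral subspace for $(\frac12,\infty)$ nearby.
\end{proof}

\subsection{Thom spectra of pairs}
Let $U$ be a space over $B$, let $C\subset U$ be closed, and let $\zeta$ be an invertible spectrum on $U$ whose twist comes from $B$. We define a twisted spectrum $\pair{U}{C}^{\zeta}$ on $B$ as the cofibre of the map between the pushforwards of $\zeta$ from $U\setminus C$ and from $U$. We call $C$ the \emph{support}, and write $Q$ for $S^Q$ in the exponent.

Only open pairs are involved, so the usual rules hold. We may replace $U$ by an open neighbourhood of $C$. Products of pairs give external products. A finite open cover of $U$ presents $\pair{U}{C}^{\zeta}$ as a colimit over the intersections.

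\begin{definition}\label{def:morphism}
A \emph{morphism} $(U',C',Q')\to(U,C,Q)$ consists of a map $f\colon U'\to U$ over $P$ with $Q'\subset f^*Q$, and a section $v$ of $f^*Q/Q'$, such that
\[
f^{-1}(C)\cap v^{-1}(0)\subset C'.
\]
Morphisms are composed by adding the sections.
\end{definition}

\begin{lem}
The assignment $(U,C,Q)\mapsto\pair{U}{C}^Q$ is a functor to $\Sp^G(P;\tau)$.
\end{lem}
\begin{proof}
Put $V=f^*Q/Q'$. The section $v$ is a map of open pairs over $U'$, from $(U',U'\setminus C')$ to the fibre product of $(V,V\setminus0)$ and $(U',U'\setminus f^{-1}C)$. Take cofibres, tensor with $S^{Q'}$, use $S^V\otimes S^{Q'}\simeq S^Q$, and push forward along $f$. The maps of pairs compose strictly. Passing from open pairs to cofibres is symmetric monoidal, and this monoidal structure gives the equivalences $S^{V\oplus V'}\simeq S^V\otimes S^{V'}$ which define $\tau$. So the construction is coherent.
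\end{proof}

\begin{rem}\label{rem:projection}
In our applications $U'$ has a map $x$ to $H$, and $v=\Pi_{Q/Q'}x$. We then speak of a \emph{projection morphism}. A composite of projection morphisms is a projection morphism, so diagrams of them commute automatically.
\end{rem}

\subsection{Virtual classes}
A \emph{Fredholm problem} $(U,C,\sigma)$ consists of a Hilbert manifold $U$, a closed subset $C$, and a smooth section $\sigma$ of a Hilbert bundle $\cE$ with Fredholm covariant derivative, such that $K=\sigma^{-1}(0)\cap C$ is compact. The index of the derivative gives an invertible spectrum $S^{-\ind\sigma}$ on $U$. Homotopies through Fredholm families, and in particular compact perturbations, induce equivalences of this spectrum.

Near $K$, choose a finite rank bundle $V$ and a map $\iota\colon V\to\cE$ which is onto the cokernels along $K$. Then
\[
M=\{(z,v)\in V\mid\sigma(z)=\iota(v)\}
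\]
is a finite-dimensional manifold near $K$, with $TM=V+\ind\sigma$. The \emph{virtual class} $[\sigma]$ is the composite of $G$-spectra
\[
\mathbb{S}\longrightarrow\pair{M}{K}^{-TM}\longrightarrow\pair{U}{C}^{-\ind\sigma}.
\]
The first map is the Pontrjagin--Thom collapse. The second is induced by the projection to $U$ and the section $v$.

\begin{lem}\label{lem:virtual}
The class $[\sigma]$ is independent of $V$, and has the following properties.
\begin{enumerate}
\item[(V1)] It is preserved by shrinking $C$, and by the inclusion of an open neighbourhood of $K$ in $U$.
\item[(V2)] It is invariant under homotopies along which the sets $K$ have compact union.
\item[(V3)] Let $(U,C',\sigma)$ be a Fredholm problem, and let $w$ be a smooth section of a finite rank bundle $W$ with $C\cap w^{-1}(0)\subset C'$. Then the map $\pair{U}{C'}\to\pair{U}{C}^W$ sends $[\sigma]$ to $[(\sigma,w)]$.
\item[(V4)] If $\sigma=(\sigma_1,\sigma_2)$ and $\sigma_2$ is transverse to zero, then $[\sigma]$ is the image of the class of $\sigma_1$ on $\sigma_2^{-1}(0)$.
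\item[(V5)] It is compatible with products, and $\Phi^{\bT}[\sigma]$ is the class of the $\bT$-fixed problem.
\end{enumerate}
\end{lem}
\begin{proof}
If $V$ is enlarged to $V\oplus V'$, the old manifold is the regular zero set of $v'$ in the new one. Pontrjagin--Thom collapses compose, so the class is unchanged. Any two choices are contained in their sum.

Property (V1) is immediate. For (V2), choose $V$ for the whole family, so that $M$ becomes a cobordism. For (V3), the bundle $V\oplus W$ is a choice for $(\sigma,w)$ with the same $M$. For (V4), a choice for $\sigma_1$ on $\sigma_2^{-1}(0)$ extends to a choice for $\sigma$ with the same $M$. For (V5), take products or fixed points of $M$ and $V$.
\end{proof}

\section{The Seiberg--Witten Equations with Boundary}

In this section we collect the analysis. We set up the configuration spaces and prove bounds which are uniform in the length of a neck. We then describe what happens when a four-manifold is cut along a hypersurface. Our conventions for the equations are those of \cite{KM}, and the equations are never perturbed to achieve transversality.

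\subsection{Configuration spaces}
Let $Y$ be closed and connected. Fix a metric, a base point and a reference spin$^c$ connection, which is the spin connection if $G=\Pin(2)$. A \emph{configuration} on $Y$ consists of a topologically trivial Hermitian line bundle $L$, a unitary connection $A$ on $L$, a spinor $\phi$ with coefficients in $L$, and a unit vector in $L$ at the base point. The group $\bT$ rotates $\phi$, and $j$ acts by conjugation. Let $H=H(Y)$ be the space of isomorphism classes of configurations of class $L^2_{5/2}$.

In Coulomb gauge we have $A=d+a+b$, with $a$ harmonic and $b$ coexact. This gauge is unique up to $H^1(Y;\bZ)$. So $H$ is a flat Hilbert bundle over $P$, and $x=(b,\phi)$ is a vector in the fibre over $a$. It is polarized by the operator $D$ which is $*d$ on $b$ and the Dirac operator twisted by $a$ on $\phi$. We use the norm
\[
\|x\|=\|(1+D^2)^{5/4}x\|_{L^2}.
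\]
It dominates the $C^0$ norm, and the spectral subspaces are orthogonal for it. The bundle $\bar H=H(-Y)$ is $H$ with the operator $-D$. For disconnected $Y$ we take products.

\begin{definition}
A \emph{marked four-manifold} is a compact spin$^c$ four-manifold $X$, spin if $G=\Pin(2)$, with a finite embedded graph $Z$. The graph meets every component of $X$, and meets $\partial X$ exactly in the base points.

A \emph{configuration} on $X$ consists of a Hermitian line bundle $L$ which is trivial on $\partial X$, a unitary connection $A$, a positive spinor $\phi$ with coefficients in $L$, and a parallel unit section of $L|_Z$.
\end{definition}

We extend the metric and the reference connection over $X$, as products near the boundary. Isomorphism classes of configurations of class $L^2_3$ form a Hilbert manifold, whose components are indexed by a subset of $H^2(X,Z;\bZ)$. As part of the data of $X$ we fix a finite invariant union $\cB(X)$ of these components.

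The space $\cB(X)$ is a Hilbert bundle over the space $\cA(X)$ of configurations with $\phi=0$. Each component of $\cA(X)$ is the quotient of an affine Hilbert space by the lattice $H^1(X,Z;\bZ)$. Restriction is a submersion $r\colon\cB(X)\to H(\partial X)$, and we also write $r$ for the map to $P(\partial X)$. The Seiberg--Witten equations define a smooth section $\sw$ of a bundle of sections of class $L^2_2$. On a collar, with outward coordinate $t$, their linear part is $\partial_t+D$.

\begin{lem}\label{lem:linear}
\begin{enumerate}
\item Let $\beta$ be a bundle map out of $H(\partial X)$ whose restriction to $H_{<0}$ is Fredholm. Then $(\sw,\beta\circ r)$ has Fredholm derivative.
\item The map $\cB(X)\to P(\partial X)$ is a composite of fibre bundles $\cB(X)\to B\to P(\partial X)$, where the first is a homotopy equivalence and $B$ is finite-dimensional and unobstructed.
\end{enumerate}
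\end{lem}
\begin{proof}
Up to compact terms, the derivative of $\sw$ is $\mathcal D=(d^+,D_A)$, where $d^+$ acts on forms modulo exact forms. We use the Atiyah--Patodi--Singer theorem in the following form: $(\mathcal D,\Pi_{<0}r)$ is Fredholm, and $\Pi_{\ge0}r$ is compact on $\ker\mathcal D$ (see \cite[\S\S17.1--17.3, 24.3]{KM} and \cite{Kha}). On $\ker\mathcal D$, the map $\beta r$ is thus a compact perturbation of the Fredholm map $\beta\Pi_{<0}r$. This proves (1).

To obtain $B$, divide $\cA(X)$ by a closed linear subspace of finite codimension. Choose it to meet the span of the lattice trivially, and so that the harmonic parts of the boundary values vanish on it. The fibres of $\cA(X)\to B$ are affine, so there is a section through smooth connections. On the components of $X$ with boundary, unique continuation shows that $D_A$ is onto and that its kernel restricts injectively to $\partial X$. The boundary values of the kernel therefore form a bundle over $B$. By the quoted theorem, the projection onto it differs from $g(D)$ by a compact operator. On forms $D$ is constant, and we use $\Pi_{<0}$.
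\end{proof}

For a local spectral section $Q$ on $\cB(X)$, put $\sigma_Q=(\sw,\Pi_Qr)$. If $Q'\subset Q$, then $\ind\sigma_{Q'}=\ind\sigma_Q+Q/Q'$. By the descent used in Lemma~\ref{lem:twist}, the objects
\begin{equation}\label{eq:xi}
\xi_X=S^{-\ind\sigma_Q}\otimes(S^Q)^{-1}
\end{equation}
glue to an invertible object of $\Sp^G(\cB(X);-\tau)$.

\subsection{Compactness}
Let $X_T$ be obtained from $X$ by attaching necks of length at least $T$ to all boundary components. The lengths may differ. The graph is extended over the necks by straight arcs.

Write $|b|=\||D|^{1/2}b\|_{L^2}$, and let $b^\pm$ be the positive and negative spectral parts of $b$. A solution on an infinite or half-infinite cylinder is \emph{bounded} if $\phi$ and $|b(t)|$ are bounded. A family of solutions is \emph{uniformly bounded} if, after gauge transformations, it is bounded in $L^2_3$ on $X$ and on all unit segments of the necks, and in every $L^2_k$ at distance at least $1$ from the boundary.

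\begin{prop}\label{prop:bounds}
Fix $R>0$. The following families are uniformly bounded.
\begin{enumerate}
\item The solutions on $X_T$, for all large $T$, whose boundary values have norm at most $R$. The same holds if two of the necks are joined at their far ends, for solutions whose restriction to $X$ lies in $\cB(X)$.
\item The bounded solutions on $\bR\times Y$.
\item The bounded solutions on $(-\infty,0]\times Y$ with $\|x(0)\|\le R$.
\end{enumerate}
The bounds in (1) do not involve $Z$, and are uniform over compact families of metrics and reference connections in the interior of $X$.
\end{prop}
\begin{proof}
We begin with (1), and let $M$ denote constants independent of the solution and of $T$. The Weitzenb\"ock formula gives
\[
d^*d|\phi|^2+|\phi|^4+\tfrac12\,\mathrm{scal}\,|\phi|^2\le0.
\]
So $|\phi|^2\le\max(0,-\frac12\mathrm{scal})$ at an interior maximum. The boundary values are bounded in $C^0$. Hence $\phi$ and $F_A^+$ are bounded pointwise.

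On a neck, the coexact part of the curvature equation reads $\dot b+Db=f$, with $f(t)$ bounded in $L^2$. Let $\kappa>0$ be the spectral gap of $D$ on coexact forms. The norm of $|D|^{1/2}e^{-t|D|}$ is integrable over $t>0$. So for $t_0\le t_1$, Duhamel's formula gives
\begin{equation}\label{eq:neck}
|b^+(t_1)|\le M+e^{-\kappa(t_1-t_0)}|b^+(t_0)|,\qquad
|b^-(t_0)|\le M+e^{-\kappa(t_1-t_0)}|b^-(t_1)|.
\end{equation}
Now let $b$ be the value on $\partial X$. By Stokes' theorem, $\|F_A^+\|^2-\|F_A^-\|^2$ on $X$ equals $\langle b,Db\rangle$ plus a constant which depends only on the component of $\cB(X)$. Therefore
\begin{equation}\label{eq:stokes}
\|F_A^-\|^2_{L^2(X)}+|b^+|^2\le M+|b^-|^2.
\end{equation}
For an open neck, \eqref{eq:neck} bounds $|b^-|$ on $\partial X$. For joined necks, it bounds $|b^-|$ by $M$ plus a small multiple of $|b^+|$ on the other component, and this is absorbed in \eqref{eq:stokes}. So $|b|$ is bounded on $\partial X$, and then along the necks by \eqref{eq:neck}. Stokes' theorem now bounds $F_A$ in $L^2$ on $X$ and on each segment.

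On a segment, choose a gauge $A=d+\alpha$ in which $\alpha$ and its restrictions to the two ends are coclosed. We may arrange that the harmonic part of $\alpha$ is bounded, so that $\alpha$ is bounded in $L^2_1$. In this gauge, for $k\le3$, the $L^2_k$ norm on a slightly smaller segment is controlled by the $L^2_{k-1}$ norm of the linear part of the equations, by lower norms, and by the value on $\partial X_T$ if the segment meets it \cite{Kha}. Since $\phi$ is bounded, this bounds $\phi$ in $L^2_1$, and then $\alpha$ in $L^2_2$. The inequality
\[
\|\nabla\phi\|_{L^4}^2\le M\|\phi\|_{L^\infty}\|\phi\|_{L^2_2},
\]
applied after a cutoff, absorbs the term $\alpha\cdot\nabla\phi$ and bounds $\phi$ in $L^2_2$. Then $\alpha$ and $\phi$ are bounded in $L^2_3$. Away from the boundary the iteration continues indefinitely, and it applies in the same way on $X$. This proves (1).

In (2) and (3), the same argument shows that each single solution is uniformly bounded along the cylinder. So the supremum of $|\phi|$ is attained on the boundary, in the interior, or by a limit of translates. The maximum principle then bounds $\phi$ independently of the solution. Letting $t_0\to-\infty$ in \eqref{eq:neck}, and also $t_1\to\infty$ in case (2), does the same for $b$. The rest is as before.
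\end{proof}

A bounded sequence $x_n$ in $H$ converges \emph{semi-strongly} if it converges in $L^2$ and $(1-g(D))x_n$ converges in norm. Here and below, convergence includes that of the points of $P$.

\begin{lem}\label{lem:boundary}
A uniformly bounded sequence of solutions has a subsequence whose boundary values converge semi-strongly. If they converge in norm, then a subsequence converges in $L^2_3$ near the boundary, up to gauge.
\end{lem}
\begin{proof}
Use the gauge above on the last segment $[-1,0]\times Y$. A subsequence converges weakly in $L^2_3$, and smoothly at $t=-1$. The quadratic terms then converge in $L^2_2$. The first claim follows from the linear estimate
\[
\|\Pi_{>0}w(0)\|\le M\bigl(\|(\partial_t+D)w\|_{L^2_2}+\|w(-1)\|\bigr),
\]
since $g(D)$ changes by compact operators as $a$ varies. The second follows from the elliptic estimate in the previous proof.
\end{proof}

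Let $\cK_R\subset H$ be the set of values $x(0)$ in Proposition~\ref{prop:bounds}(3), and let $\bar\cK_R$ be the corresponding set for $-Y$. These sets are sequentially compact for semi-strong convergence. Let $R_0$ bound $\|x(t)\|$ for all bounded solutions on $\bR\times Y$.

\subsection{Cutting along a hypersurface}
Suppose that $\partial X=Y\sqcup-Y\sqcup Y'$, and let $X'$ be obtained by identifying the first two components. Write $r=(x,y,z)$. Let $\cB^\Delta\subset\cB(X)$ be the submanifold where $x$ and $y$ lie over the same point of $P$. Let $\cB(X')$ be the union of all components of the configuration space of $X'$ which restrict into $\cB(X)$. There may be infinitely many.

\begin{lem}\label{lem:cut}
The section $x-y$ on $\cB^\Delta$ is transverse to zero. On its zero set, the jumps of $\sw$ across $Y$ are transverse to zero, and vanish exactly on $\cB(X')$. The remaining part of $\sw$ is the Seiberg--Witten section of $X'$. The inclusion $\cB(X')\to\cB^\Delta$ is a $G$-homotopy equivalence.
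\end{lem}
\begin{proof}
The first claim holds because $r$ is a submersion. Where $x=y$, there is a unique isomorphism between the two boundary configurations. Use it to glue the line bundles. Near $Y$, let $\alpha\,dt$ be the normal part of the connection, and let $w$ consist of the tangential part and the spinor. Then $w$ and $\alpha$ are piecewise $L^2_3$, and $w$ is continuous. Gauge transformations are continuous and piecewise $L^2_4$.

A piecewise $L^2_k$ section is $L^2_k$ exactly when its normal derivatives of order less than $k$ have no jumps. The jumps of orders $1,2,3$ of a gauge transformation can be chosen uniquely to cancel the jumps of orders $0,1,2$ of $\alpha$. So we may assume that $\alpha$ is $L^2_3$, and the remaining gauge transformations are $L^2_4$ on $X'$.

The section $\sw$ has the form $\partial_tw+(\text{terms without }\partial_t)$. Its jumps of orders $0,1$ are therefore related to the jumps of orders $1,2$ of $w$ by an invertible triangular transformation. This proves the second and third claims.

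For the last claim, retract both spaces onto $\phi=0$. There the difference $x-y$ and the jumps are affine maps with continuous linear right inverses. These give a deformation retraction, which commutes with $j$ because $j$ acts on forms by $-1$.
\end{proof}

The same argument shows that two half-trajectories with a common endpoint form a solution on $\bR\times Y$. Hence
\begin{equation}\label{eq:intersection}
\|x\|\le R_0\qquad\text{for all }x\in\cK_R\cap\bar\cK_R.
\end{equation}

\section{Relative Invariants and Gluing}

The goal of this section is to construct a preliminary twisted spectrum $F(Y)$, a pairing, and classes for four-manifolds, and to prove the gluing law for them. The passage to an invariant is left to Section~\ref{sec:floer}.

\subsection{Windows}

\begin{definition}\label{def:window}
A \emph{window} for $Y$ consists of numbers $R,\lambda>0$ and open sets $O\subset H$ and $\bar O\subset\bar H$, such that the following hold.
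\begin{enumerate}
\item[(W1)] Every bounded solution on $\bR\times Y$ has $\|x(t)\|<R$.
\item[(W2)] A sequence of norm at most $R$ which converges semi-strongly to a point of $\cK_R$ lies eventually in $O$. The same holds for $-Y$, $\bar\cK_R$ and $\bar O$.
\item[(W3)] If $x\in O$ and $y\in\bar O$ lie in the same fibre and $\Pi_{[-\lambda,\lambda]}(x-y)=0$, then
\[
\|\Pi_{\ge0}x\|^2+\|\Pi_{<0}y\|^2\le R^2.
\]
\end{enumerate}
\end{definition}

In (W3), and whenever $x$ and $y$ are compared, spectral subspaces refer to the operator $D$ of $Y$.

\begin{lem}\label{lem:window}
Windows exist.
\end{lem}
\begin{proof}
Put $R=R_0+2$. By compactness there is $\nu>0$ with $\|\Pi_{\ge\nu}x\|<1$ on $\cK_{R+1}$ and $\|\Pi_{\le-\nu}y\|<1$ on $\bar\cK_{R+1}$. For $\delta>0$, put
\[
O=\{x\in H\mid\|x\|<R+1,\ \|\Pi_{\ge\nu}x\|<1,\ \operatorname{dist}_{L^2}(x,\cK_{R+1})<\delta\},
\]
and define $\bar O$ symmetrically. The distance is taken in the total space. The function $\|\Pi_{\ge\nu}x\|$ is an infimum of functions $\|f(D)x\|$ with $f$ smooth and zero near $-\infty$. So it is upper semicontinuous for semi-strong convergence. Hence $O$ is open and (W2) holds.

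Suppose that (W3) fails along sequences $\delta_n\to0$ and $\lambda_n\to\infty$, at points $x_n$ and $y_n$. Then $x_n-y_n\to0$ in $L^2$, so subsequences converge in $L^2$ to a common point of $\cK_{R+1}\cap\bar\cK_{R+1}$. By \eqref{eq:intersection}, $\limsup\|\Pi_{[-\nu,\nu]}x_n\|\le R_0$. The left side of (W3) therefore has upper limit at most $R_0^2+2<R^2$, a contradiction.
\end{proof}

Fix a window. Choose a smooth non-decreasing function $\theta\colon\bR\to[0,\frac\pi2]$ with $\theta(-\mu)=\frac\pi2-\theta(\mu)$, which equals $\frac\pi4$ on $[-\lambda,\lambda]$ and $0$ near $-\infty$. For $t\in[0,1]$, put $\theta_t=(1-t)\theta+t\frac\pi4$ and
\begin{equation}\label{eq:beta}
\beta_t\colon H\oplus\bar H\to H,\qquad\beta_t(x,y)=\cos\theta_t(D)\,x-\sin\theta_t(D)\,y.
\end{equation}
The equation $\beta_0=0$ is a spectral boundary condition, and $\beta_1=0$ says that $x=y$.

\begin{lem}\label{lem:separation}
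Let $x\in O$ and $y\in\bar O$ lie in the same fibre. Suppose that $x'-x\in H_{<-\lambda}$ and $y'-y\in H_{>\lambda}$. If $\beta_t(x',y')=0$ for some $t$, then $\|x'\|\le R$ and $\|y'\|\le R$.
\end{lem}
\begin{proof}
The components of $x'$ and $y'$ in $H_{[-\lambda,\lambda]}$ agree, so (W3) applies to $x$ and $y$. We have $\theta_t\le\frac\pi4$ on negative eigenvalues and $\theta_t\ge\frac\pi4$ on the others. Hence
\[
\|\Pi_{<0}x'\|\le\|\Pi_{<0}y'\|=\|\Pi_{<0}y\|,\qquad
\|\Pi_{\ge0}y'\|\le\|\Pi_{\ge0}x'\|=\|\Pi_{\ge0}x\|.
\]
So $\|x'\|^2$ and $\|y'\|^2$ are both at most the left side of (W3).
\end{proof}

\subsection{The preliminary spectrum and its pairing}
The orthogonal complement $Q_\Delta$ of $\ker\beta_0$ is a spectral section of $H\times\bar H$ over the diagonal of $P\times P$. By Lemma~\ref{lem:high}(3), we may extend it over the closure of a tubular neighbourhood $N$. Choose numbers $\lambda<\lambda_0<\dots<\lambda_m$ such that $Q_\Delta$ contains $(H\times\bar H)_{<-\lambda_0}$ over $N$, and such that the open sets
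\[
U_i=\{a\in P\mid\pm\lambda_i\text{ are not eigenvalues of }D\}
\]
cover $P$. For a non-empty subset $I\subset\{0,\dots,m\}$, let $O_I$ be the part of $O$ over $\bigcap_{i\in I}U_i$, and put
\[
Q_I=H_{<-\lambda_{\max I}},\qquad C_I=\{x\in O_I\mid\|x-\Pi_{Q_I}x\|\le R\}.
\]
For $I\supset J$ we have $x-\Pi_{Q_I}x=(x-\Pi_{Q_J}x)+\Pi_{Q_J/Q_I}x$. So there is a projection morphism from $(O_I,C_I,Q_I)$ to $(O_J,C_J,Q_J)$.

\begin{definition}
Put
\[
F=F(Y)=\colim_I\ \pair{O_I}{C_I}^{Q_I}\ \in\Sp^G(P;\tau).
\]
The same data define $\bar F=F(-Y)$. For a disconnected manifold, we make choices on each component and take the external product.
\end{definition}

Let $x\colon\cU\to O$ be any map. We call a spectral section $Q$ over $\cU$ \emph{high} if $H_{<-\mu}\subset Q\subset H_{<-\lambda_m}$ for some constant $\mu$. We then put
\[
C_Q=\{\|x-\Pi_Qx\|\le R\}\subset\cU.
\]
For a disconnected manifold, $O$ is a product, and the conditions involving $\lambda_m$ and $R$ are imposed on each component.

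Let $\cU_I$ be the preimage of $O_I$. There are projection morphisms $(\cU_I,C_Q\cap\cU_I,Q)\to(O_I,C_I,Q_I)$. Their colimit is the \emph{tautological map}
\[
t_Q\colon\pair{\cU}{C_Q}^Q\longrightarrow F.
\]
By Remark~\ref{rem:projection}, it is natural in $\cU$, and is compatible with products and with the projection morphisms for $Q'\subset Q$.

We next define the pairing. The product $F\boxtimes\bar F$ is the colimit of the Thom spectra of the triples $(O_I\times\bar O_J,\,C_I\times\bar C_J,\,Q_I\oplus\bar Q_J)$. Shrink each support to its part over the diagonal, and then restrict each space to its part over $N$ by excision. The resulting triples have projection morphisms to $(N,\Delta,Q_\Delta)$. Indeed, over the diagonal the section vanishes exactly when
\[
\beta_0\bigl(x-\Pi_{Q_I}x,\ y-\Pi_{\bar Q_J}y\bigr)=0,
\]
and Lemma~\ref{lem:separation} gives the condition of Definition~\ref{def:morphism}.

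\begin{definition}\label{def:pairing}
Put $\Theta=S^{TP}\otimes S^{Q_\Delta}$, an invertible twisted spectrum on $P$. The \emph{pairing} is the induced map
\[
\varepsilon\colon F\boxtimes\bar F\longrightarrow\pair{N}{\Delta}^{Q_\Delta}\simeq\Delta_!\Theta.
\]
The pairing for $-Y$ is its transpose.
\end{definition}

\begin{rem}\label{rem:pairing}
Let $\cU\to O\times\bar O$ be a map over $N$, with a high spectral section $Q$. Then $\varepsilon\circ t_Q$ is the projection morphism from $(\cU,C_Q,Q)$ to $(N,\Delta,Q_\Delta)$, since this holds strictly on the diagram which defines $t_Q$.
\end{rem}

\subsection{The class of a four-manifold}
Let $X$ be a marked four-manifold, with choices as above on each boundary component. Let $\cM\subset\cB(X_T)$ be the set of solutions whose value on each boundary component has norm at most the corresponding $R$.

\begin{lem}\label{lem:neck}
For all large $T$ we have $r(\cM)\subset O$. The set $\cM$ has an open neighbourhood $\cU\subset r^{-1}(O)$ which carries high spectral sections, any two of which contain a third. For each such section $Q$, the triple $(\cU,C_Q,\sigma_Q)$ is a Fredholm problem.
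\end{lem}
\begin{proof}
Take solutions in $\cM$ with $T\to\infty$. By Proposition~\ref{prop:bounds}, a subsequence converges on each neck to a bounded half-trajectory. By Lemma~\ref{lem:boundary}, the boundary values converge semi-strongly to a point of $\cK_R$. So (W2) gives the first claim.

Now fix $T$. Then $\cM$ lies over the interior of a compact subset of the manifold $B$ of Lemma~\ref{lem:linear}. Let $\cU$ be the part of $r^{-1}(O)$ over this interior. Lemma~\ref{lem:high}(2) gives the spectral sections.

The zeros of $\sigma_Q$ in $C_Q$ are the points of $\cM$ with $\Pi_Qr=0$. Their boundary values lie in $H_{\ge-\mu}$, where semi-strong convergence is norm convergence. So they form a compact set by Lemma~\ref{lem:boundary}.
\end{proof}

By \eqref{eq:xi}, the virtual class $[\sigma_Q]$ lies in $h\bigl(\cB(X_T);\xi_X\otimes\pair{\cU}{C_Q}^Q\bigr)$. The adjoint of $t_Q$ maps $\pair{\cU}{C_Q}^Q$, viewed over $\cB(X_T)$, to $r^*F(\partial X)$.

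\begin{definition}
Let $\psi_X\in h\bigl(\cB(X);\xi_X\otimes r^*F(\partial X)\bigr)$ be the image of $[\sigma_Q]$. Here $X_T$ is identified with $X$ by compressing the necks.
\end{definition}

\begin{lem}\label{lem:independent}
The class $\psi_X$ is independent of $\cU$, $Q$, the neck lengths, and the metric and reference connection in the interior. It is unchanged by isotopy of $Z$ and by contracting an interior edge with distinct endpoints. It is multiplicative under disjoint union.
\end{lem}
\begin{proof}
Independence of $\cU$ is (V1). For $Q'\subset Q$, the projection morphism sends $[\sigma_{Q'}]$ to $[\sigma_Q]$ by (V3), and commutes with the tautological maps. This gives independence of $Q$.

The other changes are deformations. In particular, the graph enters only through finitely many linear conditions, which vary continuously and remain independent. Lemma~\ref{lem:neck} holds uniformly along a compact deformation, so (V2) applies. The last claim is (V5).
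\end{proof}

\subsection{The gluing law}
We return to the situation of Lemma~\ref{lem:cut}, with matching choices on $Y$ and $-Y$. Put $F'=F(Y')$. Since $\cB(X)\to P\times P$ is a fibre bundle, $\cB(X')\simeq\cB^\Delta$ is its homotopy pullback along the diagonal. By base change, the pairing gives a map
\[
\varepsilon_*\colon h\bigl(\cB(X);\xi_X\otimes r^*(F\boxtimes\bar F\boxtimes F')\bigr)\longrightarrow h\bigl(\cB(X');\xi_X\otimes\Theta\otimes r^*F'\bigr).
\]

\begin{theorem}\label{thm:gluing}
The family $\beta_t$ determines an equivalence $\xi_X\otimes\Theta\simeq\xi_{X'}$ over $\cB(X')$. Under this equivalence,
\[
\varepsilon_*(\psi_X)=\sum\psi_{X'}.
\]
The sum is over the $G$-orbits of components of $\cB(X')$, and has finitely many non-zero terms.
\end{theorem}
\begin{proof}
\emph{Step 1: the neck length.} Let $X'_T$ be obtained from $X_T$ by joining the necks on $Y$ and $-Y$. Consider solutions on $X'_T$ whose values on $Y'$ satisfy the bounds defining $\cM$. As $T\to\infty$, they subconverge smoothly near the joining slice to bounded solutions on $\bR\times Y$, by Proposition~\ref{prop:bounds}(1). By (W1), their values on that slice have norm less than $R$ when $T$ is large. We fix $T$ so large that this and Lemma~\ref{lem:neck} hold. Then all these solutions restrict to points of $\cM$.

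\emph{Step 2: applying the pairing.} The first step in the definition of $\varepsilon$ shrinks the support to its part over the diagonal. By (V1), we may therefore replace $\cU$ by its part over a small neighbourhood of a compact subset of $B^\Delta$, the preimage of the diagonal in $B$.

This neighbourhood is unobstructed for $H\times\bar H$, because it maps to $N$. It is unobstructed for $H(Y')$ by Lemma~\ref{lem:high}(1), because $B^\Delta\simeq\cB(X')$ and Lemma~\ref{lem:linear} applies to $X'$. As in Lemma~\ref{lem:independent}, we may thus use a high spectral section of the form $Q\oplus Q'$, where $Q'$ belongs to $Y'$. Its tautological map is the product of $t_Q$ and $t_{Q'}$.

By Remark~\ref{rem:pairing} and (V3), applying $\varepsilon$ replaces $Q$ by $Q_\Delta$ in the boundary condition. The equivalence $\pair{N}{\Delta}\simeq\Delta_!S^{TP}$ adds the equation that $x$ and $y$ lie over the same point of $P$. This equation is transverse, so by (V4) we may restrict to $\cB^\Delta$. There $\beta_0$ identifies $Q_\Delta$ with $H$. We conclude that $\varepsilon_*(\psi_X)$ is the image under $t_{Q'}$ of the virtual class of
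\begin{equation}\label{eq:homotopy}
\sigma_t=\bigl(\sw,\ \beta_t(x,y),\ \Pi_{Q'}z\bigr)\qquad\text{on }\cU\cap\cB^\Delta,\text{ with support }C_{Q'},
\end{equation}
for $t=0$.

\emph{Step 3: rotating the boundary condition.} The negative subspace of $H\oplus\bar H$ is $H_{<0}\oplus H_{>0}$. On the first summand $\cos\theta_t\ge1/\sqrt2$, and on the second $\sin\theta_t\ge1/\sqrt2$. So $\beta_t$ is Fredholm on this subspace, and each $\sigma_t$ has Fredholm derivative by Lemma~\ref{lem:linear}(1). This holds over all of $\cB^\Delta$, for any local spectral section $Q'$.

A zero of $\sigma_t$ in $\cU$ has $x\in O$ and $y\in\bar O$. By Lemma~\ref{lem:separation}, it has $\|x\|,\|y\|\le R$. If it lies in $C_{Q'}$, it therefore lies in $\cM$. Conversely, $\cM\cap\cB^\Delta\subset\cU$. So the zeros in the support form the set
\[
\{(t,u)\in[0,1]\times(\cM\cap\cB^\Delta)\mid\beta_t(x,y)=0,\ \Pi_{Q'}z=0\}.
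\]
Along a subsequence of any sequence in this set, the positive modes of $x$ and the negative modes of $y$ converge in norm, by Lemma~\ref{lem:boundary}. The equation $\beta_t=0$ expresses the remaining modes through these by bounded operators. So $x$ and $y$ converge in norm, as does $z$. By Lemma~\ref{lem:boundary} the set is compact, and (V2) gives $[\sigma_0]=[\sigma_1]$.

\emph{Step 4: closing the cut.} We have $\beta_1=(x-y)/\sqrt2$. By Lemma~\ref{lem:cut} and two applications of (V4), $[\sigma_1]$ is the class of $(\sw,\Pi_{Q'}z)$ on $\cU\cap\cB(X'_T)$. By Step 1, this open set contains every solution which enters the definition of $\psi_{X'}$. The zero set is compact, so it meets finitely many components. Finally, Steps 3 and 4 identify
\[
\xi_X\otimes\Theta=S^{-\ind\sigma_0}\otimes(S^{Q'})^{-1}
\]
with $S^{-\ind\sigma_1}\otimes(S^{Q'})^{-1}=\xi_{X'}$, compatibly with changes of $Q'$.
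\end{proof}

\section{The Floer Spectrum}\label{sec:floer}

We now apply the gluing law to cylinders. This produces the Floer spectrum and proves Theorem~\ref{thm:A}(1) and Theorem~\ref{thm:B}(1) and (2). No further analysis is needed.

\subsection{The idempotent of a cylinder}\label{subsec:idempotent}
Mark the cylinder $[0,1]\times Y$ by the straight arc through the base point. Its configuration space is homotopy equivalent to $P$, and $r$ corresponds to the diagonal. Write $\xi$ for its invertible object, and
\[
\eta\in h(P;\xi\otimes\bar F\otimes F)
\]
for its class. The object $\Lambda=\Theta\otimes\xi$ is invertible and untwisted. Let $q\colon P\times P\to P$ be the first projection. Contracting $\eta$ with the pairing gives a map
\[
\tilde e\colon F\xrightarrow{\ \eta\ }q_!\bigl(F\boxtimes(\xi\otimes\bar F\otimes F)\bigr)\xrightarrow{\ \varepsilon\ }\Lambda\otimes F.
\]

\begin{prop}\label{prop:idempotent}
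There is an equivalence $u\colon\Lambda\simeq\mathbb{S}$ such that $e=u\circ\tilde e$ is idempotent up to homotopy. If $Y$ is a boundary component of $X$, then $e_*\psi_X=\psi_X$.
\end{prop}
\begin{proof}
Gluing a cylinder to $X$ along $Y$ only lengthens a neck. By construction, $\varepsilon_*(\psi_X\boxtimes\eta)=\tilde e_*\psi_X$. So Theorem~\ref{thm:gluing} gives
\begin{equation}\label{eq:fixed}
\psi_X=m_X(\tilde e_*\psi_X)
\end{equation}
for an equivalence $m_X\colon\xi_X\otimes\Lambda\simeq\xi_X$.

Take $X$ to be the cylinder. Since $\xi$ is invertible, $m_X=1\otimes u$ for a unique homotopy class $u$. Then $e_*\eta=\eta$. The map $\tilde e$ is built from $\eta$, so this gives $e\circ\tilde e\simeq\tilde e$, and hence $e^2\simeq e$.

For general $X$, write $m_X=k\otimes u$, where $k$ is an automorphism of $\xi_X$. It acts on a different tensor factor from $e$, so \eqref{eq:fixed} reads $\psi_X=e_*(k\psi_X)$. Thus $\psi_X$ lies in the image of the idempotent $e_*$.
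\end{proof}

\begin{definition}
The \emph{Seiberg--Witten Floer spectrum} of $Y$ is
\[
\SWF(Y)=\colim\bigl(F\xrightarrow{e}F\xrightarrow{e}F\xrightarrow{e}\cdots\bigr).
\]
\end{definition}

The telescope of a homotopy idempotent in a stable presentable $\infty$-category is a direct summand, on which the idempotent is the identity. By Proposition~\ref{prop:idempotent}, each $\psi_X$ lies in the summand with coefficients in $\SWF(\partial X)$. We restrict $\varepsilon$ to the summands. Then Theorem~\ref{thm:gluing} is Theorem~\ref{thm:B}(2), and Theorem~\ref{thm:B}(1) holds by construction.

\begin{rem}\label{rem:telescope}
If $e$ factors as $i\circ\rho$, then its telescope is also that of $\rho\circ i$. In particular, if $\rho\circ i$ is an equivalence, then $\SWF(Y)$ is the source of $i$. This is how we compute it below.
\end{rem}

\subsection{Duality and invariance}

\begin{prop}
For every $E\in\Sp^G(P;\tau)$, the map
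\[
\map(\SWF(Y),E)\longrightarrow p_!\bigl(\xi\otimes\SWF(-Y)\otimes E\bigr),\qquad f\longmapsto f_*\eta,
\]
is an equivalence of $G$-spectra. In particular, $\SWF(Y)$ is compact.
\end{prop}
\begin{proof}
The cylinders on $Y$ and on $-Y$ are the same marked manifold. So $\eta$ is fixed by both idempotents, and the map is defined. Contraction with $\varepsilon$ gives a map from the right side to $\map(\SWF(Y),\Lambda\otimes E)$. Up to reordering invertible factors, one composite is induced by $\tilde e$ on $\SWF(Y)$, and the other by the corresponding map on $\SWF(-Y)$. Both are equivalences. The right side preserves colimits in $E$, which gives compactness.
\end{proof}

Since $u$ identifies $\xi$ with $\Theta^{-1}$, this proves Theorem~\ref{thm:A}(1).

\begin{prop}\label{prop:invariance}
Any two sets of auxiliary choices for $Y$ are related by an equivalence of twists which carries one Floer spectrum to the other.
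\end{prop}
\begin{proof}
Put the two sets of choices at the ends of a cylinder, marked by an arc between the base points. Its configuration space is again equivalent to $P$. Contracting its class as in Section~\ref{subsec:idempotent} gives a map
\[
\tilde e_{01}\colon\SWF_0(Y)\to\Lambda_{01}\otimes\SWF_1(Y).
\]
Here $\Lambda_{01}$ is invertible with twist $\tau_0-\tau_1$, so it is an equivalence of twists. The reversed cylinder gives $\tilde e_{10}$. By Theorem~\ref{thm:gluing} and Lemma~\ref{lem:independent}, the two composites agree with the maps $\tilde e$ for the two sets of choices, up to equivalences of the invertible factors. So both are equivalences.
\end{proof}

\section{Comparisons and Computations}

In this section we finish the proofs of the main theorems. We first treat closed four-manifolds and the reducible locus. We then compare with Manolescu's Conley index, and end with connected sums.

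\subsection{Closed manifolds and fixed points}

\begin{proof}[Proof of Theorem~\ref{thm:B}(3)]
In Coulomb gauge, $\sw$ is a fibrewise map $l+c$ of Hilbert bundles over the Picard torus of $X$, with $l$ linear Fredholm and $c$ compact. The Bauer--Furuta class is represented by the restriction of $l+\Pi_Vc$ to a large disc bundle in $l^{-1}(V)$, for a large finite-dimensional $V$ \cite[\S2]{BF}. For such $V$, the straight homotopy from $l+c$ to $l+\Pi_Vc$ has no zeros on the boundary of the large disc bundle. By (V2) and (V4), $\psi_X$ is the virtual class of the finite-dimensional map. This is the Atiyah dual of its stable cohomotopy class.
\end{proof}

The operator $D$ is constant on $H^{\bT}$. So $Q_0=H^{\bT}_{<0}$ trivializes the twist of $\Phi^{\bT}\SWF(Y)$, and Theorem~\ref{thm:A}(2) is the following statement.

\begin{prop}\label{prop:fixed}
There is an equivalence $\Phi^{\bT}\SWF(Y)\simeq S^{Q_0}$.
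\end{prop}
\begin{proof}
Use the window of Lemma~\ref{lem:window}, and a reference connection with harmonic curvature. The fixed equations are $\dot b+Db=0$ and $\dot a=\text{constant}$. For $n>\lambda_m$, put $V^-=H^{\bT}_{[-n,0)}$ and $V^+=H^{\bT}_{(0,n]}$. The open disc bundle of radius $R+1$ in $V^-$ lies in $O$. Its tautological map is a map $i\colon S^{Q_0}\to\Phi^{\bT}F$. Similarly, $V^+$ gives a map $\bar\imath$ for $-Y$.

By (V5), $\Phi^{\bT}\eta$ is the class of the fixed problem on a cylinder of length $T$, with boundary conditions at level $n$. This is cut out transversely. Its zero set is the bundle $V^+\oplus V^-$ over $P$, and the point $(y,x)$ has boundary values $y+e^{TD}x$ and $x+e^{-TD}y$. For large $T$, the exponentially small terms can be scaled to zero within $\bar O$ and $O$. Hence $\Phi^{\bT}\eta$ is the image under $\bar\imath\otimes i$ of the fundamental class of $P$.

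The map $\beta_0$ is a linear automorphism of $V^-\oplus V^+$. So, up to an equivalence of invertible objects, $\Phi^{\bT}\varepsilon\circ(i\boxtimes\bar\imath)$ is the collapse of $P\times P$ onto the diagonal. The fundamental class and this collapse form the parametrized Atiyah duality of $P$ \cite[\S18.6]{MS}. Therefore $\Phi^{\bT}e=i\circ\rho$ with $\rho\circ i$ an equivalence, and Remark~\ref{rem:telescope} applies.
\end{proof}

\subsection{Rational homology spheres}
Suppose that $b_1(Y)=0$, and take a flat reference connection. Let $q(\phi)$ be the quadratic one-form in the curvature equation. Let $\alpha(\phi)$ be the function of mean zero whose differential is the exact part of $q(\phi)$. In Coulomb gauge the flow is $\dot x+Dx+c(x)=0$, where
\[
c(b,\phi)=\bigl(q(\phi)-d\alpha(\phi),\ b\cdot\phi+\alpha(\phi)\phi\bigr).
\]
Put $V=H_{[-n,n]}$, where $\pm n$ are not eigenvalues. Let $\gamma_t$ be the flow of $\dot x+Dx+\Pi_Vc(x)=0$ on $V$. For large $n$, a large ball is an isolating neighbourhood; let $I_n$ be its Conley index. Manolescu's spectrum is $\Sigma^{-H_{[-n,0]}}I_n$, shifted by a number which depends on the metric \cite{Man03,Man16}.

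\begin{theorem}\label{thm:manolescu}
For large $n$ we have $\SWF(Y)\simeq S^{H_{<-n}}\otimes I_n$. In the trivialization of $\tau$ given by $H_{\le0}$, this is $\Sigma^{-H_{[-n,0]}}I_n$.
\end{theorem}

We use the window of Lemma~\ref{lem:window}. Put
\[
c_s=(1-s)c+s\,\Pi_V\circ c\circ\Pi_V,\qquad\bB=\{\|x\|_{L^2_2}\le R_1\},\qquad\bD=\{\|x\|\le R\}.
\]
We take $R_1$ so large that the interior of $\bB$ contains $O$, $\bar O$, and all slices of the solutions in Proposition~\ref{prop:bounds} for the cylinder and the radius $R+1$.

\begin{lem}\label{lem:orbits}
There are $n_0$ and $T_0$ with the following property. Let $n\ge n_0$ and $s\in[0,1]$. Let $x$ be a solution of $\dot x+Dx+c_s(x)=0$ in $\bB$, on a compact interval of length at least $T_0$.
\begin{enumerate}
\item Suppose that each endpoint either is at distance at least $T_0$ from $t$, or has value of norm at most $R+1$. Then $x(t)\notin\partial\bB$.
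\item The final value lies in $O$ if its norm is less than $R+1$. The same holds for the initial value and $\bar O$.
\item If both endpoints are at distance at least $T_0$ from $t$, then $\|x(t)\|<R$.
\end{enumerate}
\end{lem}
\begin{proof}
Suppose that a claim fails along a sequence with $n,T_0\to\infty$, and translate the relevant time to $0$. For $k\ge2$, the maps $c_s$ are bounded on bounded sets of $L^2_k(Y)$, uniformly in $n$ and $s$. The linear estimates for $\partial_t+D$ therefore bound $x$ in every norm away from the endpoints. They also bound it in $L^2_3$ up to any endpoint whose value has norm at most $R+1$.

So a subsequence converges locally uniformly in $L^2_2(Y)$, smoothly in the interior, and semi-strongly at such an endpoint. Since $\Pi_V\to1$ strongly, the limit is a bounded solution of the true equations on a line or a half-line. This contradicts the choice of $R_1$, the definition of $O$, or the inequality $R_0<R$, respectively.
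\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:manolescu}]
Take $m=0$ and $\lambda_0=n$, and use a cylinder of length $T\ge2T_0$. We omit the factors $S^Q$, and we ignore multiplication by units of $\pi_0^G\mathbb{S}$, which does not change telescopes.

\emph{Step 1: reduction to paths.} Split a one-form on the cylinder into its slicewise coexact part and the rest. On the rest, modulo exact forms, $d^+$ maps to paths of exact forms. This map is injective, since closed forms on the cylinder are exact. It has dense range, and its range is closed because it is a summand of a Fredholm operator. So it is an isomorphism.

The exact part of the curvature equation is therefore transverse to zero. Its zero set consists of the classes $(d+b+\alpha(\phi)\,dt,\phi)$, and so is the space of $L^2_3$ paths $x=(b,\phi)$. The remaining equation is $\dot x+Dx+c(x)=0$. The framing along the arc rotates the final value by the exponential of the integral of $\alpha(\phi)$ over the arc. We scale this integral to zero, which preserves all sets and conditions involved. By (V4) and (V2), $\eta$ is the class of the equation for paths.

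\emph{Step 2: reduction to $V$.} By (V1), we may restrict to paths in the interior of $\bB$. Now deform $c$ through the $c_s$. By Lemma~\ref{lem:orbits}(1) and (2), the zeros in the support stay away from $\partial\bB$ and have endpoints in $\bar O$ and $O$. They form a compact set, since they are bounded and the $c_s$ are compact. So (V2) applies.

At $s=1$, the equation on $V^\perp$ is linear, and is invertible with its boundary conditions. By (V4), $\eta$ is the Pontrjagin--Thom class of the open set
\[
M=\{y\in\bar O\cap V\mid\gamma_{[0,T]}(y)\subset\operatorname{int}\bB,\ \gamma_T(y)\in O\},
\]
mapped by $y\mapsto(y,\gamma_T(y))$. Its framing is that of $V$, since initial values trivialize the kernel of any linear differential equation on $V$.

Put $F_0=\pair{O\cap V}{O\cap V\cap\bD}$. We have shown that $e$ factors through the natural map $F_0\to F$. By Remark~\ref{rem:telescope}, $\SWF(Y)$ is the telescope of the resulting endomorphism $e_0$ of $F_0$. On $V$, the pairing is given by $\beta_0$, and by Lemma~\ref{lem:separation} it is homotopic through the $\beta_t$ to the map given by $x-y$. Contracting the class of $M$ with this map sets $y=x$. So $e_0$ is the collapse onto $M\cap O$, followed by $\gamma_T$.

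\emph{Step 3: the Conley index.} As in Szymczak's description of the Conley index \cite{Szy}, we identify it with the telescope of a partial flow map. We work in $V$. Let $N_1$ be the set of points whose backward orbit stays in $\bB$ for time $T_0$. Let $N_0\subset N_1$ be the set of points reached from $N_1\cap\partial\bB$ by flowing forward within $\bB$.

By Lemma~\ref{lem:orbits}(1), orbits leave $\bB$ within time $T_0$ after meeting $N_1\cap\partial\bB$. So $N_0$ is compact, and $(N_1,N_0)$ is an index pair for the maximal invariant set in $\bB$. That set is bounded in every Sobolev norm independently of $n$, so it is Manolescu's invariant set, and $N_1/N_0\simeq I_n$.

By (1) and (2) of the lemma, $N_0\cap\bD=\emptyset$ and $N_1\cap\bD\subset O$. Collapsing onto a neighbourhood of $N_1\cap\bD$ thus defines a map $i\colon N_1/N_0\to F_0$.

In the other direction, send $x\in O\cap V$ to $\gamma_T(x)\in N_1/N_0$ if its orbit stays in $\operatorname{int}\bB$ for time $T$, and to the base point otherwise. To check continuity, suppose that the orbit stays in $\bB$ and meets $\partial\bB$ at time $t$. Then $t>T-T_0\ge T_0$ by (1), so $\gamma_T(x)\in N_0$. If $x$ is not sent to the base point, then $x\in O\cap\bar O$ by (2), and $x\in\bD$ by (W3). We thus get a map $\rho\colon F_0\to N_1/N_0$.

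By construction, $i\circ\rho=e_0$. By (2) and (3), a point of $N_1$ whose orbit avoids $N_0$ for time $T$ lies in $O\cap\bD$. So $\rho\circ i$ is the time $T$ map of the semiflow on $N_1/N_0$. This semiflow is continuous \cite[Theorem 4.2]{Sal}, so $\rho\circ i$ is homotopic to the identity. The telescope of $e_0$ is therefore $I_n$.
\end{proof}

\subsection{Positive scalar curvature and connected sums}

\begin{lem}\label{lem:psc}
Let $X$ be a marked spin four-manifold with a metric of positive scalar curvature which is a product near the boundary. Suppose that $b^+(X)=0$, and that $Z\to X$ is an isomorphism on $H^0$ and $H^1$. Let $\cB(X)$ be the component of the trivial line bundle. Then $\cB(X)$ is contractible, and for suitable windows
\[
\psi_X\colon\mathbb{S}\to p_!\bigl(\xi_X\otimes r^*F(\partial X)\bigr)
\]
is an equivalence.
\end{lem}
\begin{proof}
The space $\cB(X)$ is contractible because $H^1(X,Z)=0$. On each boundary component $D$ is invertible over all of $P$, so $H_{<0}$ is a spectral section. For small $R$, put
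\[
O=\{\|x\|<2R,\ \|\Pi_{>0}x\|<R/2\},
\]
and define $\bar O$ symmetrically. Then (W3) is clear, and (W1) holds because we may take $R_0=0$.

For (W2), note that $\phi$ has no positive interior maximum. So for $R\le1$, the bounds of Proposition~\ref{prop:bounds}(3) are linear in $R$, when measured from a flat connection. The equations on $[-\ell,0]$ then give
\[
\|\Pi_{>0}x(0)\|\le Me^{-\kappa\ell}R+M_\ell R^2
\]
for some $\kappa>0$. Choosing first $\ell$ and then $R$ makes this less than $R/2$.

The projection morphisms to $(P,P,H_{<0})$ are equivalences over each $\bigcap_{i\in I}U_i$, since $O_I$ is fibrewise convex and $O_I\setminus C_I$ retracts onto a sphere bundle in $H_{<0}/Q_I$. So $F\simeq S^{H_{<0}}$. By (V3), $\psi_X$ becomes the class of $(\sw,\Pi_{<0}r)$.

At a zero of this section, the boundary value $x$ is small and lies in $H_{>0}$. The Chern--Simons--Dirac functional $\mathcal L(x)$ is the sum of a positive quadratic term and a cubic term, so it is non-negative. The energy identity \cite[\S4.5]{KM} reads
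\[
\int_{X_T}\Bigl(|F_A|^2+|\nabla_A\phi|^2+\tfrac14|\phi|^4+\tfrac14\mathrm{scal}\,|\phi|^2\Bigr)=-2\mathcal L(x).
\]
So the trivial configuration is the only zero. There the Dirac operator with its boundary condition is invertible, by the Weitzenb\"ock formula. The cokernel of $(d^+,\Pi_{<0}r)$ has dimension $b^+(X)=0$ \cite[Proposition 4.9]{APS}, and the conditions along $Z$ cut its kernel $H^1(X;\bR)$ transversely to zero. The virtual class of a single transverse zero is an equivalence.
\end{proof}

The lemma applies to the following two pairs of manifolds:
\begin{enumerate}
\item $D^4\sqcup D^4$ marked by the base points, and $S^3\times[0,1]$ marked by an arc;
\item $S^2\times D^2$ marked by the base point, and $D^3\times S^1$ marked by its core circle and an edge to the base point. The circle has the bounding spin structure.
\end{enumerate}
Within each pair the boundaries agree, and the two classes correspond under an equivalence of the objects $\xi_X$. By Theorem~\ref{thm:gluing}, replacing one member by the other inside a marked four-manifold preserves its class, up to an equivalence of the invertible coefficients.

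\begin{proof}[Proof of Theorem~\ref{thm:A}(4)]
Let $W$ be the one-handle cobordism from $Y_1\sqcup Y_2$ to $Y=Y_1\#Y_2$, marked by a tripod. Let $W'$ be its reverse. Restriction to either end identifies $\cB(W)$, up to homotopy, with $P(Y_1)\times P(Y_2)=P(Y)$. As in Proposition~\ref{prop:invariance}, the classes of $W$ and $W'$ give maps in both directions between $\SWF(Y_1)\boxtimes\SWF(Y_2)$ and $\SWF(Y)$, covering equivalences of twists. By Theorem~\ref{thm:gluing}, their composites are the maps of the composite cobordisms.

One composite is the cylinder on $Y_1\sqcup Y_2$, with $D^4\sqcup D^4$ replaced by $S^3\times[0,1]$. Its graph consists of the two straight arcs and an edge through the neck.

The other composite is the cylinder on $Y$, with a neighbourhood $S^2\times D^2$ of the separating sphere replaced by $D^3\times S^1$. Its graph is the core circle with a tail to each end. After contracting one edge and expanding another, it is a straight arc joined by one edge to the core circle. The spin structure on this circle bounds, because the circle is the double of an interval.

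Both composites are thus obtained from cylinders by the replacements above. They therefore induce equivalences, and so does $W$.
\end{proof}

\end{document}
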